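# Deterministic Truthful Combinatorial Auctions Beyond the VCG Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n$ submodular or subadditive bidders and $m$ items, the best known deterministic truthful auctions with polynomial communication have approximation ratio about $\sqrt m$, and no VCG-based auction does better. We give a deterministic truthful auction that, for $n=\mathrm{poly}(m)$, achieves ratio $m^{o(1)}$ up to an additive loss of one bidder's value. One fair coin removes the additive loss. So do two extra copies of each item, with no randomness. With ten copies the deterministic ratio is polylogarithmic.

## 1. Introduction

Lehmann, Lehmann and Nisan [LLN] gave a greedy 2-approximation for welfare with submodular bidders, and showed by example that their greedy scheme cannot be made truthful. How well an efficient truthful auction can do has since been a central question of algorithmic mechanism design.

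### Previous results

- Without incentives, a 2-approximation is possible even for subadditive bidders [F].
- Randomized universally truthful mechanisms achieve $O((\log\log m)^3)$ for subadditive bidders [AKS] and $O(\log\log m)$ for XOS bidders [RS].
- For deterministic truthful mechanisms, the ratio $O(\sqrt m)$ of [DNS05] has been improved only to $O(\sqrt{m/\log m})$, by Qiu and Weinberg [QW]. For general valuations the best ratio is $O(m/\log m)$ [QW].
- These deterministic mechanisms are VCG-based, or *maximal-in-range* (MIR). With polynomial communication, MIR mechanisms have ratio $\Omega(\sqrt m/\log m)$ for submodular bidders and $\Omega(m/\log m)$ for general bidders [QW].
- With $\kappa\ge3$ copies of each item, Bartal, Gonen and Nisan [BGN] achieve $O(\kappa m^{1/(\kappa-2)})$ deterministically, for general valuations.

Qiu and Weinberg note that no polynomial-communication deterministic truthful mechanism has ever outperformed MIR mechanisms, and they record the conjecture that none can.

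### Model

Valuations $v_i$ on the item set $M$ are monotone and integer-valued, with $v_i(\emptyset)=0$. They are accessed by value queries and by demand queries with fixed tie-breaking. "Polynomial" refers to $m$, $n$ and the bit length of the values. Let $\mathrm{OPT}$ be the optimal welfare with one copy of each item, and let $v_{\max}=\max_i v_i(M)$.

*Truthful* has its usual meaning: no bidder gains by misreporting, whatever valuations the others report. Thus answering queries honestly is an ex-post Nash equilibrium. For the stronger notion in which honesty must be dominant against arbitrary behavior in the protocol, polynomial lower bounds on the ratio are known [Q]. All our mechanisms are individually rational and charge nonnegative payments.

### New results

**Theorem 1.** For subadditive bidders there is a deterministic truthful mechanism that makes polynomially many queries and always has welfare at least
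$$\mathrm{OPT}/\alpha-v_{\max},\qquad \alpha=2^{O(\log^{1-\delta}m)}\log^3 n,$$
where $\delta>0$ is an absolute constant. In polynomial time one can achieve $\alpha=O(m^{\varepsilon}\log^3n)$ for every fixed $\varepsilon>0$. For general valuations one can achieve $\alpha=O(\sqrt m\log^3 n)$ in polynomial time.

No MIR mechanism comes close to this guarantee. Adding the $n$ grand-bundle allocations to its range would give a $2\alpha$-approximate MIR mechanism, so the lower bounds of [QW] apply to $\alpha$. For general valuations, the exponent $1/2$ is optimal even without incentives [NS].

**Corollary 2.** The mechanism is a deterministic $2\alpha$-approximation whenever $v_{\max}\le \mathrm{OPT}/(2\alpha)$. Using **one fair coin** to choose between it and a second-price auction for $M$ gives a universally truthful $2\alpha$-approximation on every instance.

In the next two theorems each bidder uses at most one copy of an item, and the benchmark is the optimum that uses all the copies.

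**Theorem 3.** For subadditive bidders and **three copies** of each item, there is a deterministic truthful $6\alpha$-approximation on every instance, with $\alpha$ and the complexity as in Theorem 1.

**Theorem 4.** For subadditive bidders and **ten copies** of each item, there is a deterministic truthful $O(\log^{16}m\log^2n)$-approximation that makes polynomially many queries.

To our knowledge, the previous bounds for three and ten copies were $O(\sqrt{m/\log m})$ and $O(m^{1/8})$.

**What is not proved.** We do not remove the additive term when there is one copy and no coin. Taking the better of two truthful mechanisms need not be truthful, so the conjecture remains open in that strict form.

### The idea

Selling items sequentially at the right uniform price gives high welfare. But if the price depends on a late bidder's report, that bidder can manipulate what earlier bidders leave behind. Randomized mechanisms avoid this by sampling.

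We instead let a few groups of bidders each run a sale, at a price guessed from the reports outside the group. As in a hat puzzle, one guess is always right. Sales with smaller quotas have priority. A group must avoid everything that a higher-priority sale might sell, under any reports by the group that keep its own sale active.

This creates a tree of hypothetical sales. Truthfulness requires that no branch of the tree return to the original group, and we arrange this with the Lovász local lemma.

Hat puzzles were introduced to derandomize digital-goods auctions in [AFGHIS]. The fixed-price arguments of Section 2 are standard [DNS06, D, BBM]. Reserving a copy for the top bidder comes from [BGN].

## 2. Witnesses and atoms

Valuations are subadditive except in Section 4.5.

### Sales and witnesses

A *sale* at price $\lambda$ visits a list of bidders in order. Each takes its demand set from the remaining items, at $\lambda$ per item. If the sale has a *quota*, it stops as soon as the number of items taken reaches or exceeds the quota.

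A set $X$ is *$\mu$-supported* for $i$ if $v_i(Y)\ge\mu|Y|$ for all $Y\subseteq X$. A demand set $X$ at price $\mu$ is $\mu$-supported, because $v_i(Y)\ge v_i(X)-v_i(X\setminus Y)\ge\mu|Y|$. A *witness* of rate $\mu$ and size $s$ is an allocation of $s$ items in which every bundle is $\mu$-supported for its owner.

Suppose a sale at price $\lambda\le\mu/2$ reaches all the owners, and at most $x$ items are withheld or taken. Each owner could buy what remains of its bundle, so
$$\text{total utility}\ \ge\ \lambda(s-x).\tag{1}$$
If nothing is withheld and there is no quota, adding the revenue shows that the welfare is at least $\lambda s$.

**Lemma 5.** For any set $I$ of bidders, one can compute in polynomial time, querying only $I$, a witness whose value $W(I)=\mu s$ satisfies $\mathrm{OPT}(I)/\beta\le W(I)\le\mathrm{OPT}(I)$, where $\beta=O(\log^2m)$.

*Proof.* Given an allocation $(S_i)$ of welfare $U>0$, put
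$$\phi(\lambda)=\sum_i\max_{X\subseteq S_i}\big(v_i(X)-\lambda|X|\big),$$
and let $s(\lambda)$ be the total size of the maximizing sets. Then $\phi(U/2m)\ge U/2$, $\phi(U)=0$, and $\phi(\lambda)-\phi(2\lambda)\le\lambda s(\lambda)$. Repeatedly doubling $\lambda$ from $U/2m$ therefore finds a witness of value $U/O(\log m)$.

Let $a=\max_{i\in I}v_i(M)$, which we may assume positive. Applying this argument to an optimal allocation shows that some witness has value $\mathrm{OPT}(I)/O(\log m)$ and rate in $[a/2m,\,ma]$. Run a sale at each price $2^ra/(8m)\le ma$, for $r\ge 0$. By (1), the best sale has welfare $\mathrm{OPT}(I)/O(\log m)$. Extract a witness from its allocation as above. ∎

### Atoms

Pad with zero bidders so that $n\ge4$ is a power of two. Fix a bidder $\tau$, the *anchor*, who will receive nothing. Order the others cyclically starting from $\tau+1$. For Theorem 1 the anchor is an added zero bidder.

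Let $K$ be an integer chosen later, and put
$$\gamma=\lceil 2\beta(1+\log n)\rceil+1,\qquad C=\gamma K+1,\qquad \Delta_j=C^j.$$
A *$j$-atom* is an inclusion-minimal dyadic interval $I$ of bidders with $\tau\notin I$ and $W(I)\ge\Delta_j$. We call $j$ its *level*. Let $n_j$ be the number of $j$-atoms. Two facts follow from the definition.

- **(A1)** The $j$-atoms are disjoint. Whether $I$ is a $j$-atom, and what its witness is, depend only on the valuations in $I$.
- **(A2)** Every $(j+1)$-atom contains a $j$-atom.

**Lemma 6.** If $0<v_{\max}\le\mathrm{OPT}/C^2$, there is a level $g\ge0$ with
$$n_g\ge K>n_{g+1},\qquad n_{g+2}=0,\qquad \Delta_g>\mathrm{OPT}/C^2.$$

*Proof.* Choose $j$ with $\Delta_{j+1}\le\mathrm{OPT}<\Delta_{j+2}$. Then $\Delta_j>v_{\max}\ge1$.

Mark the dyadic intervals that contain $\tau$ or a $j$-atom. At most $(n_j+1)(1+\log n)$ intervals are marked, and at most $n_j+1$ of them are singletons. Every bidder lies in a marked singleton or in an unmarked child of a marked interval. An unmarked interval has optimum below $\beta\Delta_j$. Hence
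$$C\Delta_j\le\mathrm{OPT}\le\gamma(n_j+1)\Delta_j,$$
so $n_j\ge K$. Let $g\ge j$ be the largest level with $n_g\ge K$. Since $\Delta_{g+2}>\mathrm{OPT}$, we have $n_{g+2}=0$. ∎

## 3. A pointer that does not return

Fix an alphabet of $\sigma\ge2$ *colors*. A *pattern* is a word of length $T$ together with one of 27 *tags*. A *tape* is a sequence indexed by $\mathbb Z$. To *expand* a tape at position $p$ is to replace that entry by zero, one or two arbitrary entries, moving the later entries accordingly.

Let $x,x'$ be patterns and $p,p'\in[T]$. We call $(x,p)$ and $(x',p')$ *$d$-linked* if there are two tapes, spelling their words in positions $1,\dots,T$, that become equal after expansions at $p$ and $p'$ respectively and a shift by at most $d$. Tags are unconstrained.

This relation is symmetric. Given $x,p,p'$, the expansion lengths and the shift, all but $2d+7$ letters of $x'$ are determined. So the number of possible $x'$ is at most
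$$D_d=27\cdot 9(2d+1)\sigma^{2d+7}.$$

**Lemma 7.** Let $Q=16D_{13}$ and $k=2\sigma Q$. For some $T=2^{\sigma^{O(1)}}$ with $T\ge100k$, one can give each pattern $x$ a *pointer* $\pi(x)\in[T]$ and a number $\chi(x)\in[Q]$ with the following properties, where patterns are linked at their pointers.

- **(P1)** Distinct 13-linked patterns have different values of $\chi$.
- **(P2)** If $x_0,\dots,x_r$ are distinct, $1\le r\le k$, and consecutive ones are $13k$-linked, then $|\pi(x_0)-\pi(x_r)|>20k$.

*Proof.* Choose the pairs $(\pi(x),\chi(x))$ independently and uniformly. For a bad event $E$ involving $|E|$ patterns, put $w_E=2^{|E|}\Pr[E]$.

The local lemma [EL] says that all bad events can be avoided if $\Pr[E]\le w_E\prod_{F}(1-w_F)$ for every $E$, where $F$ ranges over the events sharing a pattern with $E$. It therefore suffices to show that the weights of the events involving any one pattern sum to at most $1/2$.

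For (P1), a bad event specifies two distinct patterns, pointers at which they are linked, and a common value of $\chi$. Its probability is $(TQ)^{-2}$. A pattern lies in at most $T^2D_{13}Q$ such events, whose total weight is at most $4D_{13}/Q=1/4$.

For (P2), a bad event specifies a violating sequence and all its pointers. Its probability is $T^{-(r+1)}$. There are at most $(40k+1)T^r$ choices of pointers whose first and last entries are within $20k$. Given the pointers, a fixed pattern lies in at most $(r+1)D_{13k}^r$ sequences. The total weight is at most
$$2^{k+1}k(k+1)(40k+1)D_{13k}^k/T,$$
which is at most $1/4$ for some $T=2^{\sigma^{O(1)}}$. ∎

## 4. Proof of Theorem 1

Fix an integer $L\ge1$ and apply Lemma 7 with colors $0,\dots,L$, so $\sigma=L+1$. Put
$$K=100T,\qquad N=9\cdot27^4\sigma^3T,\qquad b=\max\{\lceil m^{1/L}\rceil,\ 4(N+1)\}.$$
An atom whose witness has size $s$ gets color $\lfloor\log_b s\rfloor$. The *$(j,c)$-sale* has price $\Delta_j/(2b^{c+1})$ and quota $b^{c-1}$.

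### 4.1 Claims and their trees

The entries of our tapes are *cards*. A card has a color, and is either labeled by an atom or blank.

A *state* consists of an integer $u$, a tag, and two tapes, called even and odd. It determines the following.

- Its *level* is $j=\lfloor u/K\rfloor$. The tape with the parity of $j$ is *active*.
- Its *pattern* $x$ consists of the tag and the colors in positions $1,\dots,T$ of the active tape.
- Its *color* $c$ is the color in position $\pi(x)$.
- Its *gap* is the set of bidders strictly between the atoms in positions $\pi(x)-1$ and $\pi(x)+1$.
- Its *key* is $(c,\chi(x),j\bmod 2)$. Keys are ordered lexicographically, and there are $k$ of them.

A *step* from a state does three things in order.

1. It expands the active tape at the pointer into zero, one or two blank cards of any colors.
2. It shifts each tape by at most 13, changes $u$ by at most 13, and chooses any tag.
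3. On the tape that is now active, it replaces zero, one or two consecutive cards by one blank card of any color. This card must lie at the pointer of the resulting pattern.

The *children* of a state are the states of strictly smaller key reachable in one step. A state has at most $N$ children, and any path of descendants has fewer than $k$ steps.

A *claim* is a triple $(B,u,c)$. Here $u=jK+e$ with $j\ge0$ and $0\le e<K$, the set $B$ consists of the bidders strictly between some two $j$-atoms, and $c$ is a color. The number $e$ is a guess for $n_{j+1}$. Let $n_h^B$ be the number of $h$-atoms disjoint from $B$. The *partner level* $j^*$ is $j+1$ if $e\ge K/2$, and $j-1$ otherwise.

The *root state* of the claim has integer $u$ and tag $(n_j^B\bmod3,\ u\bmod 9)$. For $h\in\{j,j^*\}$, its tape of the parity of $h$ is built as follows. List the $h$-atoms disjoint from $B$ in bidder order. If $h=j$, insert a blank card of color $c$ in the place of $B$. Put the card of rank $o_h+r$ in position $r$, where
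$$o_h=2T+\left\lfloor\frac{(h+1)K-u}{8}\right\rfloor .$$
Fill the remaining positions with blank cards of color 0.

The claim is *valid* if the card of $B$ lies at the pointer of the root state and
$$n_j^B\ge K-1,\qquad n_{j+1}^B\le e\le n_{j+1}^B+4,\qquad n_{j+2}^B=0.$$
By (A1), validity and the root state depend only on valuations outside $B$.

Call positions $-T,\dots,2T$ the *zone* of a tape. Call a claim *borderline* if $u$ is within $T$ of a multiple of $K$.

**Lemma 8.** Consider a valid claim of level $j$.

(a) Apart from the card of $B$, the zone of its level-$j$ tape consists of atoms. If the claim is borderline, the zone of its other tape also consists of atoms, and the lower-level zone lies entirely before the higher-level zone in bidder order.

(b) Every descendant of the root has level $j$ or $j^*$. Level $j^*$ occurs only if $u$ is within $13k$ of a multiple of $K$.

(c) On any path from the root, each gap is bounded by atoms of the root's tapes, and the gaps are pairwise disjoint.

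*Proof.* (a) We have $2T\le o_j\le14.5T$, and the level-$j$ list has at least $K=100T$ cards. This gives the first statement.

For a borderline claim, the lower-level zone has ranks in $[0.8T,4.2T]$, and the higher-level zone has ranks in $[13.3T,16.7T]$. The partner list is long enough to contain its zone: $n^B_{j+1}\ge K-T-4$ if $j^*=j+1$, and $n^B_{j-1}\ge n^B_j$ otherwise. By (A2), the atoms among the first $13T$ higher-level cards contain at least $13T-1$ lower-level cards. This proves the ordering.

(b) Along a path, $u$ changes by less than $13k\le T$.

(c) A step moves a card by at most 15 positions. So a card that reaches the vicinity of a pointer on the path was either created along the path or started in the zone.

Consider the states of one level on the path. Their keys differ, so their patterns differ. Between consecutive such states their tape is only shifted, so their patterns are $13k$-linked. By (P2), their pointers are pairwise more than $20k$ apart, while cards move by less than $15k$ in total.

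Hence the cards replaced at one of these states, together with their two neighbors, are disjoint from the cards involved at any other. Each gap is therefore bounded by original atoms of the zone, and gaps of the same level are disjoint. Gaps of different levels are disjoint by (a) and (b). ∎

For a state $S$ in the tree of a valid claim, with level $j$ and color $c$, define $\mathrm{Sold}(S)$ recursively. Withhold $\mathrm{Sold}(S')$ for every child $S'$. Run the $(j,c)$-sale on the remaining items for the bidders in the gap of $S$, using their reported valuations. Let $\mathrm{Sold}(S)$ be the set of items taken. These sales are simulations. The *sale of the claim* is the one at its root.

### 4.2 The mechanism

A valid claim $(B,u,c)$ of level $j$ *invites* a bidder $i\in B$ if $B$ contains at most one $j$-atom that does not contain $i$.

> An invited bidder receives the set it takes in the sale of the inviting claim, and pays that sale's price for it. All other bidders receive nothing and pay nothing.

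Call a valid claim *live* if $B$ contains at most two $j$-atoms. Every claim that invites someone is live.

### 4.3 Feasibility and truthfulness

**Lemma 9.** Two distinct live claims have root states with different keys. The root with the larger key has a child with the same gap and the same sold set as the other root.

*Proof.* Consider a live claim of level $j$. For every $h\ge j$, at most four $h$-atoms meet $B$: at most two lie inside it by (A2), and at most two cross its ends. Hence $n_{j+2}\le4$ and $|e-n_{j+1}|\le4$.

Let the two claims be $(B,u,c)$ and $(B',u',c')$, of levels $j$ and $j'$. Each of these levels has at least $K-1$ atoms, so $|j-j'|\le1$. If $j=j'$, then $|u-u'|\le8$. If $j'=j+1$, then $e\ge K-5$ and $e'\le8$, so $|u-u'|\le13$ and both claims are borderline. The case $j=j'+1$ is symmetric.

*The keys differ.* If $j\ne j'$, the parities differ. If $j=j'$, both active tapes expand to the list of all $j$-atoms, with offsets differing by at most one. So the patterns are 13-linked.

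Suppose these patterns were equal. The tags would force $u=u'$ and $n_j^B=n_j^{B'}$. The gaps would then start after the same atom and contain equally many atoms. So $B=B'$ and $c=c'$, a contradiction. The patterns are therefore distinct, and (P1) separates the keys.

*The child.* Suppose the second claim has the smaller key. Let $h$ be a level that can occur in its tree. Either $h=j=j'$, or, by Lemma 8(b) and the bounds above, both claims are borderline and have the same pair of levels.

Compare each claim's level-$h$ tape with the list of all $h$-atoms. By Lemma 8(a) there are three cases.

- If $h$ is the claim's own level, the atoms in its gap have been replaced by one card.
- If $h$ is a lower partner level, the omitted atoms come after the zone.
- If $h$ is a higher partner level, at most four atoms are omitted, and they come before the zone.

The two claims' offsets for level $h$ differ by at most two.

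Now take a step from the first root. Expand its card into the true colors of the $j$-atoms in $B$. Adopt the integer and tag of the second root, and align the tapes by shifts of at most six. Finally, replace the $j'$-atoms in $B'$ by a card of color $c'$.

On every tape that can become active, the resulting child agrees with the second root in positions $[-T/2,\,3T/2]$, except that the newly expanded cards are blank. Since $15k<T/2$, no other positions affect either tree. By Lemma 8(c), the expanded cards never bound a gap below the child. Thus the two trees have the same gaps, levels and colors, and so the same sold sets. ∎

By Lemmas 8(c) and 9, distinct live claims have disjoint gaps, so each bidder is invited at most once. Their sales also sell disjoint sets, because one withholds everything the other sells. The allocation is therefore feasible.

For truthfulness, fix a bidder $i$. By (A1), which claim invites $i$, if any, is independent of $v_i$. The tree of that claim depends only on valuations outside $B$. By Lemma 8(c), so do the items withheld from its sale.

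Whether the sale reaches $i$, and which items remain at that time, depend in addition only on earlier members of $B$. Thus $i$ receives its favorite bundle from a menu that it cannot influence.

### 4.4 Welfare and complexity

Put $\alpha=2b^2C^3$. We may assume $0<v_{\max}\le\mathrm{OPT}/\alpha$, since otherwise the guarantee is trivial. Take $g$ from Lemma 6. Then
$$v_{\max}\le\Delta_{g-1}/(2b^2).\tag{2}$$

Let $u=gK+n_{g+1}$. Let $x$ be the pattern formed by the colors of the $g$-atoms of ranks $o_g+1,\dots,o_g+T$, with tag $((n_g-1)\bmod3,\ u\bmod9)$. Let $I$ be the atom of rank $o_g+\pi(x)$, let $c$ be its color, and let $B$ be the set of bidders between its two neighboring atoms.

The claim $(B,u,c)$ is valid, and its root has pattern $x$. It invites every member of $B$, because $I$ is the only $g$-atom in $B$.

The root and each of its children have level at least $g-1$ and some color $c'\le c$. By (2), one bidder in such a sale takes at most
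$$2b^{c'+1}v_{\max}/\Delta_{g-1}\le b^{c'-1}$$
items. Each of these sales therefore sells at most $2b^{c-1}$ items. In total, at most $2(N+1)b^{c-1}\le b^c/2$ items are withheld or taken at the root.

Let $\lambda=\Delta_g/(2b^{c+1})$ be the root's price. If its quota is reached, the revenue is at least $\lambda b^{c-1}$. Otherwise the sale reaches all of $I$. The witness of $I$ has size at least $b^c$ and rate at least $2\lambda$, so by (1) the total utility is at least $\lambda b^c/2$. In both cases the welfare is at least
$$\lambda b^{c-1}=\frac{\Delta_g}{2b^2}\ge\frac{\mathrm{OPT}}{\alpha}.$$

Our parameters give
$$\alpha=O\big(m^{2/L}\,2^{L^{O(1)}}\log^6m\,\log^3n\big).$$
There are fewer than $2n$ witnesses to compute, polynomially many levels, and at most $n^2K\sigma$ claims per level. Each tree has at most $N^k=2^{L^{O(1)}}$ states. The functions $\pi$ and $\chi$ depend only on $L$, and are found by exhaustive search without any queries.

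For constant $L$ everything runs in polynomial time. For $L=\lceil\log^\delta m\rceil$ with $\delta$ small enough, the number of queries is polynomial and $\alpha=2^{O(\log^{1-\delta}m)}\log^3n$.

### 4.5 General valuations

Let $W(I)$ be the optimum of the configuration LP for $I$. This LP maximizes $\sum_{i\in I,X}y_{i,X}v_i(X)$ over $y\ge0$, with total weight at most one on each bidder and each item. It is solvable in polynomial time with demand queries [NS]. Use the LP optimum for all bidders in place of $\mathrm{OPT}$, which only strengthens the conclusion. Lemma 6 then holds with $\beta=1$.

Take $L=1$ and give every atom color 0. Give every level-$j$ sale price $\Delta_j/(2m)$ and quota $\sqrt m$. Feasibility and truthfulness are unchanged.

Put $\alpha=8(N+1)C^3\sqrt m=O(\sqrt m\log^3n)$, so that we may assume $v_{\max}\le\Delta_{g-1}/(8(N+1)\sqrt m)$. Consider the claim constructed in Section 4.4. At its root and children, each bidder takes at most $\sqrt m$ items. So at most $2(N+1)\sqrt m$ items are withheld or taken. Bundles meeting these items contribute at most $\Delta_g/4$ to the LP solution of $I$.

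If the quota is reached, the revenue is at least $\Delta_g/(2\sqrt m)$. Otherwise, averaging each bidder's options over its remaining LP bundles gives total utility at least $3\Delta_g/4-m\cdot\Delta_g/(2m)=\Delta_g/4$. Either bound is at least $\mathrm{OPT}/\alpha$. ∎

## 5. Two extra copies remove the additive loss

By a *scheme* we mean a truthful mechanism for each choice of anchor, in which the anchor is never invited and uninvited bidders receive nothing. The scheme of Section 4 has the following property, since the inviting claim's card has rank at most $15.5T$.

**(∗)** If $i$ is invited, then for some $j$ there are at least $K-1$ $j$-atoms, of which at most $K/4$ lie entirely before $i$.

**Lemma 10.** Suppose a scheme uses $\kappa$ copies of each item, satisfies (∗) with $K\ge5$, and has welfare at least $\mathrm{OPT}/\alpha-v_{\max}$ for every anchor. Then there is a deterministic truthful mechanism using $\kappa+2$ copies with welfare at least $\mathrm{OPT}/(2\alpha)$.

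*Proof.* Rank the bidders by $v_i(M)$, breaking ties toward smaller indices. Offer bidder $i$ the choice between:

- its menu in the scheme, anchored at the highest-ranked *other* bidder; and
- the bundle $M$, priced at the least nonnegative integer value of $v_i(M)$ that would put $i$ among the top two.

Ties are resolved in favor of $M$. The combined menu is independent of $v_i$, so the mechanism is truthful.

Let $t$ and $t'$ be the first and second bidders in the ranking. Each is served from a private copy of the items. All other bidders cannot afford $M$ and have the same anchor $t$, so they fit in the remaining $\kappa$ copies.

We claim that $t$ and $t'$ are not both invited. Suppose $t$ is invited under anchor $t'$ and $t'$ is invited under anchor $t$, with levels $j$ and $j'$ in (∗). By symmetry assume $j\ge j'$. At least $3K/4-2$ of the $j$-atoms lie on the cyclic arc strictly from $t$ to $t'$. Each contains a $j'$-atom, and under anchor $t$ all of these precede $t'$. This contradicts (∗).

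If $t$ is uninvited, it takes $M$. Otherwise $t'$ takes $M$. In that case $t$ faces a price of at most $v_{t'}(M)+1$ for $M$, so by integrality and the tie rule it obtains value at least $v_t(M)-v_{t'}(M)$. Either way, the top two obtain at least $v_{\max}$ together.

The others obtain the welfare of the scheme anchored at $t$, less the share of $t'$. This is at least $\mathrm{OPT}/\alpha-2v_{\max}$. The total is at least
$$\max\{v_{\max},\ \mathrm{OPT}/\alpha-v_{\max}\}\ge\mathrm{OPT}/(2\alpha).\qquad∎$$

By subadditivity, the optimum with $\kappa$ copies is at most $\kappa\cdot\mathrm{OPT}$: split each bundle according to the copy each item comes from. Theorem 3 now follows from Section 4 and Lemma 10.

## 6. Proof of Theorem 4

When different sales use different copies, they cannot interfere. It is then enough that one group agrees on a good price. We use a deterministic two-group analogue of consensus estimates [GH]. The function $h$ below resembles a centered coloring [DFMS].

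Use $\sigma=\lfloor\log_2m\rfloor+1\ge2$ colors, and give an atom with witness size $s$ the color $\lfloor\log_2s\rfloor$. Put $H=10\sigma^6$ and $K=100H$.

A *histogram* is a vector in $\mathbb N^\sigma$ with sum $H$. Two histograms are *adjacent* if one is obtained from the other by moving at most one unit between coordinates. They are *near* if two such moves suffice.

**Lemma 11.** There are color-valued functions $f_1,f_2$ such that every pair of histograms $x,y$ satisfies at least one of the following.

1. The color $f_1(x,y)$ occurs in $x$, and $f_1(x',y)=f_1(x,y)$ for all $x'$ adjacent to $x$.
2. The color $f_2(x,y)$ occurs in $y$, and $f_2(x,y')=f_2(x,y)$ for all $y'$ adjacent to $y$.

*Proof.* Put $R=2\sigma^5$ and $r=\lceil\sigma\log_2((H+1)R)\rceil+1$. Then $H/\sigma>\max\{4R,2r\}$.

Choose a uniformly random function $h$ from histograms to $[R]$. Consider paths of $r$ distinct histograms in which consecutive ones are near. The expected number of such paths on which $h$ takes at most $\sigma$ values is at most
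$$(H+1)^\sigma\sigma^{4r}\cdot R^\sigma(\sigma/R)^r=((H+1)R)^\sigma2^{-r}<1.$$
Fix an $h$ with no such path.

Let $f_1(x,y)$ be the least $c$ with $x_c\ge4h(y)$. Let $A(x)$ be the set of $\theta\in[R]$ such that $|x_c-4\theta|\le1$ for some $c$. Then $|A(x)|\le\sigma$. If $h(y)\notin A(x)$, alternative 1 holds.

Now consider the nearness graph on $h^{-1}(A(x))$. Its components have diameter less than $r$. All its vertices adjacent to a given histogram $y$ are near each other, so they lie in one component. Let $f_2(x,y)$ be the first most frequent color of the lexicographically first vertex of that component. If there is no such component, let $f_2(x,y)=0$.

If $h(y)\in A(x)$, every $y'$ adjacent to $y$ selects the component of $y$. The selected color occurs in $y$ at least $H/\sigma-2r>0$ times. So alternative 2 holds. ∎

**The scheme.** There are four *lanes* $\ell=0,1,2,3$.

- Lanes 0 and 1 use the largest level $j\ge0$ with $n_j\ge K-1$ and $n_{j+1}\ge2>n_{j+2}$.
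- Lanes 2 and 3 use the largest level $j\ge0$ with $n_j\ge K-1$.

A lane is off if there is no such level. For a lane that is on, define $p$ and $q$ by
$$6H\ell+2H<p\le6H\ell+4H,\qquad p\equiv n_j+H\ell\pmod{2H},\qquad q=n_j-p-H.$$
Let $x$ be the color histogram of the $j$-atoms of ranks $6H\ell+1,\dots,6H\ell+H$. Let $y$ be the histogram of ranks $p+1,\dots,p+H$.

Each lane has two sales without quotas, each on its own copy of the items.

- The first has color $f_1(x,y)$. It visits, in order, the bidders for whom the number of $j$-atoms entirely before them lies in $[6H\ell,\,6H\ell+H)$.
- The second has color $f_2(x,y)$. It visits, in reverse order, the bidders for whom the number of $j$-atoms entirely after them lies in $[q,\,q+H)$.

A sale of color $c$ has price $\Delta_j/2^{c+2}$. Its *parameters* are whether it is on, its level, its color and, for a second sale, $q$.

A visited bidder $i$ is *invited* if the parameters stay the same however the atoms containing $i$ are changed. Here we allow, at each level, either no atom containing $i$ or one atom of any color. Only invited bidders receive and pay for what they take.

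**Truthfulness.** By (A1), the invariance of the parameters, and their values when invariant, are independent of $v_i$. Given the parameters, whether $i$ is visited and what remains for it depend only on the bidders preceding it in the sale's direction.

It remains to check that the eight sales visit disjoint sets of bidders. At a common level this follows from the rank ranges. The level of lanes 2 and 3 is at least that of lanes 0 and 1. So by (A2), bidders in lanes 2 and 3 are preceded by at least $12H$ atoms of the level of lanes 0 and 1. Bidders in lanes 0 and 1 are preceded by at most $11H$ such atoms.

Thus the scheme is truthful. The rank ranges also give (∗).

**Welfare.** Put $\alpha=4C^2$, assume $0<v_{\max}\le\mathrm{OPT}/\alpha$, and take $g$ from Lemma 6. If $n_{g+1}\le K-3$, consider lanes 2 and 3. Otherwise consider lanes 0 and 1. These two lanes have level $g$, and they keep it when each $n_j$ changes by at most one. In at least one of them, $p$ is neither the first nor the last integer of its range. Fix that lane.

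Change the atoms containing a bidder visited by the first sale. Then $x$ is replaced by an adjacent histogram. The number $p$ and the ranks of all later atoms shift by the same amount, so $y$ is unchanged. Likewise, a change at a bidder visited by the second sale leaves $x$ and $q$ unchanged, and replaces $y$ by an adjacent histogram.

By Lemma 11, one of the two sales invites everyone it visits, and these bidders include a $g$-atom of the sale's color $c$. That atom's witness has size at least $2^c$ and rate at least twice the price. By (1), the welfare is at least $\Delta_g/4\ge\mathrm{OPT}/\alpha$.

Finally, $C=O(\log^8m\log n)$, so $\alpha=O(\log^{16}m\log^2n)$. Queries are needed only for the witnesses and the sales. We do not claim polynomial running time here, because $h$ is found by exhaustive search. Lemma 10 with $\kappa=8$ proves Theorem 4. ∎

Each of the eight sales is itself a truthful single-copy mechanism. Adding the second-price auction for $M$, a uniform choice among nine deterministic mechanisms therefore achieves ratio $O(\log^{16}m\log^2n)$ with a single copy.

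## References

[AFGHIS] G. Aggarwal, A. Fiat, A. Goldberg, J. Hartline, N. Immorlica, M. Sudan. Derandomization of auctions. STOC 2005.

[AKS] S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. SODA 2021.

[BBM] M.-F. Balcan, A. Blum, Y. Mansour. Item pricing for revenue maximization. EC 2008.

[BGN] Y. Bartal, R. Gonen, N. Nisan. Incentive compatible multi unit combinatorial auctions. TARK 2003.

[D] S. Dobzinski. Two randomized mechanisms for combinatorial auctions. APPROX 2007.

[DFMS] M. Dębski, S. Felsner, P. Micek, F. Schröder. Improved bounds for centered colorings. SODA 2020.

[DNS05] S. Dobzinski, N. Nisan, M. Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. STOC 2005.

[DNS06] S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.

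[EL] P. Erdős, L. Lovász. Problems and results on 3-chromatic hypergraphs and some related questions. 1975. For the general form, see N. Alon and J. Spencer, *The Probabilistic Method*, Lemma 5.1.1.

[F] U. Feige. On maximizing welfare when utility functions are subadditive. SIAM J. Computing, 2009.

[GH] A. Goldberg, J. Hartline. Competitiveness via consensus. SODA 2003.

[LLN] B. Lehmann, D. Lehmann, N. Nisan. Combinatorial auctions with decreasing marginal utilities. EC 2001; Games and Economic Behavior, 2006.

[NS] N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. J. Economic Theory, 2006.

[Q] F. V. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773, 2026.

[QW] F. V. Qiu, S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. STOC 2024.

[RS] A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.
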